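\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
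\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ediv}{\operatorname{\overline{div}}}

\title[Uniqueness of CMC foliations]{Uniqueness of CMC foliations of asymptotically flat manifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\emergencystretch=3em

\begin{abstract}
Let $M^{n+1}$, $n\ge2$, be an asymptotically flat end with nonzero mass and any decay rate $\tau>(n-1)/2$. We prove that, up to a compact set, $M$ has exactly one foliation by hypersurfaces of nonzero constant mean curvature. The leaves are not assumed to be compact, stable, or centred. We also prove that every closed embedded stable CMC hypersurface enclosing a sufficiently large fixed ball is a leaf of this foliation. This solves the uniqueness problem of Huisken and Yau in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

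Let $M^{n+1}$, $n\ge2$, be the complement of a ball in $\R^{n+1}$, with a smooth metric $g=\delta+h$. We call $M$ an \emph{asymptotically flat end} if, for some $\tau>\frac{n-1}2$,
\begin{equation}\label{eq:AF}
\sum_{j=0}^3|x|^j|\partial^jh|=O(|x|^{-\tau}),\qquad \Scal_g\in L^1(M),\qquad \Scal_g=o(|x|^{-n-1}).
\end{equation}
This is the range of decay rates in which the ADM mass
\begin{equation}\label{eq:mass}
m:=\frac1{2n|\Sp^n|}\lim_{\rho\to\infty}\int_{|x|=\rho}\sum_{i,j}(\partial_jh_{ij}-\partial_ih_{jj})\frac{x_i}{|x|}
\end{equation}
is well defined. A \emph{CMC foliation} is a smooth codimension one foliation each of whose leaves has constant mean curvature $H$; the constant may change from leaf to leaf. Closed hypersurfaces are always connected and embedded. A closed CMC hypersurface $\Sigma$, with unit normal $\nu$ and shape operator $A$, is \emph{stable} if
\begin{equation}\label{eq:stable}
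\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)f^2\,d\mu\le\int_\Sigma|\nabla f|^2\,d\mu\qquad\text{whenever }\int_\Sigma f\,d\mu=0 .
\end{equation}

In 1996, Huisken and Yau \cite{HY} foliated every three-dimensional asymptotically Schwarzschild end of positive mass by stable CMC spheres, and used the foliation to define a centre of mass. Ye \cite{Ye} constructed a CMC foliation of asymptotically Schwarzschild ends in all dimensions, for $m\ne0$. The asymptotic assumptions were later weakened by Huang \cite{Huang} and Nerz \cite{Nerz} for $n=2$, and by Eichmair and Koerber \cite{EK} for all $n$. We call the result the \emph{canonical foliation}; its construction is recalled in Proposition~\ref{prop:canonical}. The construction uses the chart, and whether the outcome is determined by the geometry alone is the content of the following two problems.

\begin{problem}\label{prob:fol}
Let $m\neq0$. Does every foliation of a neighbourhood of infinity by closed CMC hypersurfaces agree with the canonical foliation outside a compact set?
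\end{problem}

\begin{problem}\label{prob:stable}
Let $m\ne0$. Is there a ball such that every closed stable CMC hypersurface enclosing it is a leaf of the canonical foliation?
\end{problem}

Ye \cite{Ye} proved uniqueness among foliations that satisfy a priori regularity and balancing conditions at infinity, and for $n=2$ under a pinching condition on the diameters of the leaves. Problem~\ref{prob:stable} was raised for $n=2$ by Huisken and Yau \cite{HY}, whose uniqueness theorem requires the ball to grow as $H\to0$. Qing and Tian \cite{QT} solved it for spheres in three-dimensional asymptotically Schwarzschild ends of positive mass. Their theorem was extended to more general three-dimensional ends by Ma \cite{Ma1} and, for all $\tau>\frac12$ when $\Scal_g\ge0$, by Eichmair and Koerber \cite{EK}. These arguments rest on estimates that are special to surfaces, such as the inequality of Christodoulou and Yau \cite{CY}. In higher dimensions, Brendle \cite{Brendle} classified the closed CMC hypersurfaces of the exact Schwarzschild exterior, and Eichmair and Metzger \cite{EM} proved that large isoperimetric regions are unique in asymptotically Schwarzschild manifolds of positive mass. To our knowledge, both problems have remained open for $n\ge3$, even for asymptotically Schwarzschild ends.

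In this article we answer both questions affirmatively in every dimension. For the first one, we do not need the leaves to be compact, complete, or properly embedded.

\begin{thmA}
Let $M^{n+1}$, $n\ge2$, be an asymptotically flat end with $m\ne0$, and let $\F$ be a CMC foliation of a neighbourhood of infinity with no minimal leaf. Then $\F$ coincides with the canonical foliation outside a compact set.
\end{thmA}

\begin{thmB}
Let $M^{n+1}$, $n\ge2$, be an asymptotically flat end with $m\ne0$. There is $\rho_*>0$ such that every closed stable CMC hypersurface enclosing $\{|x|\le\rho_*\}$ is a leaf of the canonical foliation.
\end{thmB}

\begin{corollary}
Problems~\ref{prob:fol} and~\ref{prob:stable} have positive answers for every $n\ge2$.
\end{corollary}
\begin{proof}
Large coordinate spheres have positive mean curvature. By the maximum principle at its farthest point, a closed leaf that reaches far enough is not minimal. Apply Theorem~A to the restriction of the foliation to a smaller neighbourhood of infinity. The second problem is answered by Theorem~B.
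\end{proof}

No topological assumption is made on the hypersurfaces, and no sign is imposed on the scalar curvature. Euclidean space shows that $m\ne0$ is needed. In Theorem~B, stability cannot be omitted, by the examples of Ma \cite{Ma2}. Neither can the enclosing condition, since the ends constructed by Carlotto and Schoen \cite{CS} have positive mass and contain Euclidean half-spaces.

\subsection{Strategy and organization}
Our starting point is the method with which Sampaio and Silva \cite{SS1,SS2} bounded the mean curvature of CMC foliations of complete manifolds. If $N$ is the unit normal of the foliation, they choose functions $\kappa,\lambda$ of $H$ so that $N(H)$ cancels from the divergence of $\kappa N+\lambda\nabla_NN$. They integrate against the ambient volume and trade the uncontrolled field $\nabla_NN$ for the Hessian of a cutoff function. On balls of radius comparable to $|x|$, this gives an $L^{n+2}$ bound for $H$. As $n+2$ exceeds the ambient dimension, a calibration argument improves it to $|H|\le C/|x|$ (Proposition~\ref{prop:decay}). This estimate produces compact leaves and gives the diameter pinching that had to be assumed before. It follows that the leaves blow down to a single sphere. For stable hypersurfaces we reach the same conclusion by testing \eqref{eq:stable} with the coordinate functions.

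It remains to show that this sphere is centred. The difficult case, as in \cite{QT}, is that of a sphere through the origin. We prove that $|\mathring A|\le C|x|^{-1-\tau}$ at all scales at once (Proposition~\ref{prop:umbilic}). The tangential part of the position vector is then close to a conformal Killing field of $\R^{n+1}$, and the Codazzi equation gives $m|\xi|^2=0$ for the centre $\xi$ of the blow-down (Proposition~\ref{prop:centre}).

Section~\ref{sec:prelim} contains the identities, the compactness tools, and the flow field. Theorems~A and~B are proved in Section~\ref{sec:proof}. Appendix~\ref{app:LS} constructs the canonical foliation under the assumptions \eqref{eq:AF}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and identities}
Only a neighbourhood of infinity matters, so we cut off $h$ and regard $g$ as a smooth metric on $\R^{n+1}$. After decreasing $\tau$ we may assume that
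\begin{equation}\label{eq:tau}
\tfrac{n-1}2<\tau<n-1,\qquad\tau\notin\mathbb Z .
\end{equation}
A bar marks a Euclidean quantity. The product $x\cdot y$, the norm $|x|$, the open balls $B_\rho(x)$ and $B_\rho=B_\rho(0)$, the area $|\Sigma|$, the volume $|\Omega|$, and the perimeter $P$ are Euclidean. The perimeter for $g$ is $P_g$, and $\omega_n$ is the volume of the unit ball of $\R^n$.

On a closed hypersurface, $\nu$ is the outer unit normal, $A:=\nabla\nu$, $H:=\frac1n\tr A$, and $\mathring A:=A-HI$. The complement of a ball is simply connected, so a foliation of it has a unit normal field $N$. For a foliation we put $A:=-\nabla N|_{TL}$, where $TL$ is the tangent space of the leaves, and
\[
\divg N=-nH,\qquad T:=\nabla_NN .
\]
The two conventions agree when $N=-\nu$. The field $T$ is tangent to the leaves, and $|A|^2\ge nH^2$.

\begin{lemma}[\cite{BKO}; \cite{SS1,SS2}]\label{lem:T}
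One has $\divg T=|A|^2+\Ric(N,N)-nN(H)$. If $\lambda\in C^1$ is constant along the leaves and $\chi\in C^2$ has compact support in the foliated region, then
\begin{equation}\label{eq:trade}
\int\lambda\langle T,\nabla\chi\rangle=\int\lambda\big(\tr_{TL}\Hess\chi+nH\,N(\chi)\big).
\end{equation}
\end{lemma}
\begin{proof}
Commuting derivatives gives $\divg\nabla_NN=\tr\big((\nabla N)^2\big)+\Ric(N,N)+N(\divg N)$, and $\tr((\nabla N)^2)=|A|^2$ because $\nabla N$ takes values in $TL$. Since $\nabla\lambda$ is normal to the leaves,
\[
\divg\big(\lambda(\nabla\chi-N(\chi)N)\big)=\lambda\big(\tr_{TL}\Hess\chi-\langle T,\nabla\chi\rangle+nH\,N(\chi)\big),
\]
and \eqref{eq:trade} follows by integration.
\end{proof}

We also use $N$ as a calibration. Let $U$ be a bounded open set with closure in the foliated region, and let $E$ be a set whose boundary in $U$ is smooth with inner normal $N$. If $F$ has finite perimeter and $E\triangle F\Subset U$, the divergence theorem gives
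\begin{equation}\label{eq:calib}
P_g(E;U)\le P_g(F;U)+n\int_{E\setminus F}H-n\int_{F\setminus E}H .
\end{equation}

On any closed hypersurface $\Sigma$, the traced Codazzi equation reads $\divg_\Sigma\mathring A-(n-1)\,dH=\Ric(\nu,\cdot)$. Hence, for every tangent field $Z$,
\begin{equation}\label{eq:codazzi}
\int_\Sigma\Ric(\nu,Z)\,d\mu=-\int_\Sigma\tr\big(\mathring A\circ\nabla^\Sigma Z\big)\,d\mu-(n-1)\int_\Sigma Z(H)\,d\mu .
\end{equation}

\subsection{The mass and the canonical foliation}
Let $\cG$ and $\fs=\sum_{i,j}(\partial_i\partial_jh_{ij}-\partial_i\partial_ih_{jj})$ be the linearizations at $\delta$, in the direction $h$, of the Einstein tensor and of the scalar curvature. Then $\ediv\cG=0$, $\overline{\tr}\,\cG=-\frac{n-1}2\fs$, and
\begin{equation}\label{eq:lin}
\Ric-\tfrac12\Scal_g\,g=\cG+O(|x|^{-2-2\tau}),\qquad\Scal_g=\fs+O(|x|^{-2-2\tau}).
\end{equation}
Since $2+2\tau>n+1$, \eqref{eq:AF} and \eqref{eq:mass} give
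\begin{equation}\label{eq:s}
\fs\in L^1(\R^{n+1}),\qquad\fs=o(|x|^{-n-1}),\qquad\int_{\R^{n+1}}\fs\,dx=\fm:=2n|\Sp^n|\,m .
\end{equation}
If $Y$ is a conformal Killing field of $\R^{n+1}$ and $\Omega$ is a smooth bounded domain, the divergence theorem yields
\begin{equation}\label{eq:poho}
\int_{\partial\Omega}\cG(Y,\bar\nu)\,d\bar\mu=-\frac{n-1}{2(n+1)}\int_\Omega\fs\,\ediv Y\,dx .
\end{equation}
This is the Pohozaev identity behind the known expression of the mass through the Einstein tensor; see \cite{Herzlich,MT}.

The next statement is essentially known \cite{Ye,Nerz,EK}. We need it under the precise assumptions \eqref{eq:AF} and for both signs of the mass, so we prove it in Appendix~\ref{app:LS}.

\begin{proposition}[the canonical foliation]\label{prop:canonical}
Let $m\ne0$. A neighbourhood of infinity is smoothly foliated by spheres $\cS_R$, $R>R_0$, of constant mean curvature $1/R$, with $R^{-1}\cS_R\to\Sp^n$ as $R\to\infty$. If $R_k\to\infty$, and $\Sigma_k$ are closed hypersurfaces of constant mean curvature $1/R_k$ such that $R_k^{-1}\Sigma_k\to\Sp^n$ in $C^2$, then $\Sigma_k=\cS_{R_k}$ for large $k$.
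\end{proposition}

\subsection{Compactness and monotonicity}
We use four standard facts. In the first three, $g_k\to\delta$ in $C^3_{\rm loc}(U)$ for an open set $U\subset\R^{n+1}$, and $E_k$ are sets whose boundaries $S_k$ in $U$ are smooth, with constant $g_k$-mean curvatures bounded independently of $k$.

\begin{itemize}
\item[(G1)] \emph{Monotonicity} \cite[\S17]{Simon}. A varifold limit of $S_k$ has density at least $1$ at every point of $U$ that is a limit of points of $S_k$. Quantitatively, if $x\in S_k$, $t|H_k|\le1$, and $g_k$ is $C^2$-close to $\delta$ at scale $t$ on $B_t(x)\subset U$, then $|S_k\cap B_t(x)|\ge c_nt^n$.
\item[(G2)] \emph{Allard's theorem} \cite{Allard}, with Schauder estimates. If $S_k$ converges as a varifold to a smooth hypersurface with multiplicity one, then it converges graphically in $C^3_{\rm loc}(U)$.
\item[(G3)] \emph{Compactness of almost minimizers.} Suppose that
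\[
P_{g_k}(E_k;U')\le P_{g_k}(F;U')+\int_{E_k\triangle F}f_k\qquad\text{whenever }E_k\triangle F\Subset U'\Subset U,
\]
with $f_k\ge0$ bounded in $L^{n+2}_{\rm loc}(U)$. Then a subsequence converges in $L^1_{\rm loc}(U)$ to a set $E$, and the perimeter measures converge. If $f_k\to0$ in $L^{n+2}_{\rm loc}(U)$, then $E$ minimizes perimeter in $U$. This is the cut-and-paste argument of \cite[\S21.5]{Maggi}.
\item[(G4)] \emph{The theorem of Delgadino and Maggi} \cite{DM}. If $E\subset\R^{n+1}$ has finite volume and finite perimeter, and $\int_{\partial^*E}\ediv_{\partial^*E}X=n\int_{\partial^*E}X\cdot\bar\nu$ for all $X\in C^1_c(\R^{n+1};\R^{n+1})$, then $E$ is a finite union of disjoint open unit balls, up to a null set.
\end{itemize}
By Reshetnyak's continuity theorem, convergence of the sets and of their perimeter measures implies varifold convergence of the boundaries.

\begin{definition}
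A sequence of closed CMC hypersurfaces $\Sigma_k=\partial\Omega_k$, with $\Omega_k$ bounded, is \emph{diverging} if $0\in\Omega_k$ and $r_k:=\min_{\Sigma_k}|x|\to\infty$. We put $R_k:=1/H_k$. A diverging sequence is \emph{round} if the sets $R_k^{-1}\Omega_k$ are uniformly bounded, converge in $L^1$ to a unit ball with any centre, and $R_k^{-n}|\Sigma_k|\to|\Sp^n|$.
\end{definition}

For such sequences we usually drop the index. Statements are meant for large $k$, constants do not depend on $k$, and $o(1)$ refers to $k\to\infty$. Comparison with coordinate spheres at the nearest and the farthest point of $\Sigma$ gives
\begin{equation}\label{eq:rR}
H>0,\qquad r\le2R,\qquad\max_\Sigma|x|\ge R/2 .
\end{equation}
Written in Euclidean terms, the first variation formula for $g$ says that, for Lipschitz fields $X$,
\begin{equation}\label{eq:FV}
\Big|\int_\Sigma\Big(\ediv_\Sigma X-\frac nRX\cdot\bar\nu\Big)d\bar\mu\Big|\le C\int_\Sigma|x|^{-\tau}\Big(|DX|+\frac{|X|}{|x|}+\frac{|X|}R\Big)d\bar\mu .
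\end{equation}
Put $\Theta(\rho):=|\Sigma\cap B_\rho|/(\omega_n\rho^n)$.

\begin{lemma}\label{lem:mono}
For a diverging sequence and $0<\sigma\le R$,
\begin{equation}\label{eq:mono}
\big(1-C\sigma/R-Cr^{-\tau}\big)\sup_{\rho\le\sigma}\Theta(\rho)\le\Theta(\sigma).
\end{equation}
In particular, $\Theta(\rho)\le CR^{-n}|\Sigma\cap B_R|$ for $\rho\le R$, and $\Theta(\rho)\le CR^{-n}|\Sigma|$ for all $\rho$.
\end{lemma}
\begin{proof}
For $\rho<\sigma$ let $X:=\big(\max\{|x|,\rho\}^{-n}-\sigma^{-n}\big)_+x$. Since $\ediv_\Sigma(|x|^{-n}x)\ge0$, we have $\ediv_\Sigma X\ge n\rho^{-n}\mathbf 1_{B_\rho}-n\sigma^{-n}\mathbf 1_{B_\sigma}$. By \eqref{eq:FV}, first for almost all $\rho,\sigma$ and then for all by left continuity,
\[
\Theta(\rho)-\Theta(\sigma)\le C\int_{\Sigma\cap B_\sigma}|x|^{-n}\big(|x|/R+|x|^{-\tau}\big)\,d\bar\mu .
\]
Summation over the dyadic annuli between $r$ and $\sigma$ bounds the right side by $C(\sigma/R+r^{-\tau})\sup_{(0,\sigma]}\Theta$. This proves \eqref{eq:mono}. For the last assertions, take $\sigma$ to be a small fixed multiple of $R$.
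\end{proof}

If $R^{-n}|\Sigma|$ is bounded, then $\int_{\Sigma\cap B_\rho}|x|^{-1}\,d\bar\mu\le C\rho^{n-1}$, because $n\ge2$. The error term of \eqref{eq:FV} then disappears in every blow-down at a scale $\rho_k\le CR_k$, even for fields that do not vanish near the origin.

\subsection{The flow field}
For a CMC foliation we use the field of \cite{SS1} with power weights,
\[
V:=H_+^{n+1}N+\frac{n+1}nH_+^nT .
\]
It is of class $C^1$ because $n\ge2$.

\begin{lemma}[integral bound]\label{lem:Lp}
Let $\F$ be a CMC foliation of $B_2$ for a metric that is sufficiently $C^2$-close to $\delta$. Then $\int_{B_1}|H|^{n+2}\le C(n)$.
\end{lemma}
\begin{proof}
We have $T(H)=0$. By Lemma~\ref{lem:T}, the terms containing $N(H)$ cancel, and
\[
\divg V=\frac{n+1}nH_+^n\big(|A|^2+\Ric(N,N)\big)-nH_+^{n+2}\ge H_+^{n+2}-CH_+^n .
\]
For $\chi\in C_c^2(B_2)$, integration by parts and \eqref{eq:trade} give
\[
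\int\chi\divg V=-(n+2)\int H_+^{n+1}N(\chi)-\frac{n+1}n\int H_+^n\tr_{TL}\Hess\chi .
\]
Take $\chi=\zeta^{n+2}$, where $\zeta\in C_c^\infty(B_2)$, $0\le\zeta\le1$, and $\zeta=1$ on $B_1$. Then
\[
\int(\zeta H_+)^{n+2}\le C\int(\zeta H_+)^{n+1}+C\int(\zeta H_+)^n .
\]
Young's inequality and the bound on the volume of $B_2$ give $\int(\zeta H_+)^{n+2}\le C$. The negative part of $H$ is estimated by reversing $N$.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proof}

\subsection{Decay of the mean curvature}
For $n=2$ the next estimate also follows from the curvature estimate of Meeks, P\'erez, and Ros \cite{MPR}.

\begin{proposition}\label{prop:decay}
Every CMC foliation of a neighbourhood of infinity satisfies $|H(x)|\le C/|x|$ for large $|x|$.
\end{proposition}
\begin{proof}
Suppose that $|x_k|\to\infty$ and $|x_k||H(x_k)|\to\infty$. Translate and rescale $B_{|x_k|/2}(x_k)$ to $B_2$. We obtain metrics converging to $\delta$ in $C^3$, and foliations whose mean curvature functions satisfy $H_k(0)\to+\infty$ for a suitable choice of $N$. By Lemma~\ref{lem:Lp}, $\int_{B_1}|H_k|^{n+2}\le C$. In particular $\inf_{B_{1/2}}|H_k|\le C$. By continuity and Sard's theorem, there are regular values $t_k\to\infty$ of $H_k$ attained at points $y_k\in B_{1/2}$.

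Let $S_k$ be the component of $\{H_k=t_k\}\cap B_1$ through $y_k$. Since $\nabla H_k$ is parallel to $N$, it is a piece of a leaf, with mean curvature $t_k$. It is connected and properly embedded in $B_1$, so it divides $B_1$ into two open sets. Let $E_k$ be the one with inner normal $N$. It satisfies \eqref{eq:calib}.

Now move $y_k$ to the origin and dilate by $t_k$. The domains exhaust $\R^{n+1}$, and the hypersurfaces have mean curvature $1$. The integral of $|H_k|^{n+2}$ is multiplied by $t_k^{-1}$, so it tends to zero. By (G3), a subsequence of the sets converges, together with the perimeter measures, to a perimeter minimizer $E$. By (G1), $E$ has nonzero perimeter. Passing to the limit in the first variation formula and using minimality, we get
\[
n\int_{\partial^*E}X\cdot\bar\nu=\int_{\partial^*E}\ediv_{\partial^*E}X=0\qquad\text{for all }X\in C^1_c .
\]
Thus $D\mathbf 1_E=0$, a contradiction.
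\end{proof}

\subsection{Leaves and stable hypersurfaces are round}

\begin{proposition}\label{prop:leaves}
Let $\F$ be a CMC foliation of the complement of a closed ball, with $H>0$ everywhere. Every diverging sequence of closed leaves of $\F$ has a round subsequence.
\end{proposition}
\begin{proof}
By \eqref{eq:rR}, $N$ is the inner normal of $\Sigma$. Since $H=1/R$ on all of $\Sigma$, Proposition~\ref{prop:decay} gives $\Omega\subset B_{CR}$. By \eqref{eq:calib} and $H>0$,
\begin{equation}\label{eq:outer}
P_g(\Omega)\le P_g(F)\qquad\text{for every bounded }F\supset\Omega .
\end{equation}
Taking a ball for $F$, we get $|\Sigma|\le CR^n$. Hence $\Theta\le C$ by Lemma~\ref{lem:mono}.

Let $E_k:=R_k^{-1}\Omega_k$. By \eqref{eq:calib} and Proposition~\ref{prop:decay}, (G3) applies in $\R^{n+1}\setminus\{0\}$ with $f_k=C/|x|$. A subsequence converges in $L^1$ to a bounded set $E$. The perimeter measures converge away from the origin, and hence on $\R^{n+1}$, because $\Theta\le C$. By \eqref{eq:rR} and (G1), $E$ is not empty. By \eqref{eq:FV} and (G4), $E$ is a finite union of disjoint unit balls.

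We show that there is only one ball. Let $F\supset E$ be a bounded set of finite perimeter. By \eqref{eq:outer}, $P(E_k)\le P(E_k\cup F)+o(1)$. The inequality $P(E_k\cap F)+P(E_k\cup F)\le P(E_k)+P(F)$ and lower semicontinuity then give
\begin{equation}\label{eq:outerlimit}
P(E)\le P(F).
\end{equation}
A Hausdorff limit of the $\partial E_k$ is connected, and by (G1) it agrees with $\partial E$ away from the origin. So $\partial E$ is connected. If $E$ had two or more balls, two of them would be tangent. Filling the gap between them inside a cylinder of small radius $t$ about their common axis lowers the perimeter by $2\omega_nt^n+O(t^{n+1})$. This contradicts \eqref{eq:outerlimit}.
\end{proof}

The next proof follows the equality case of Reilly's eigenvalue inequality \cite{Reilly}.

\begin{proposition}\label{prop:stable}
Every diverging sequence of stable CMC hypersurfaces has a round subsequence.
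\end{proposition}
\begin{proof}
Let $b\in\R^{n+1}$ be defined by $\int_\Sigma(x-b)\,d\mu=0$, and put
\[
I_1:=R^{-2}\int_\Sigma|x-b|^2\,d\bar\mu,\qquad I_2:=\int_\Sigma|x|^{-2-\tau}|x-b|^2\,d\bar\mu .
\]
Insert the components of $x-b$ in \eqref{eq:stable} and add. Since $|A|^2\ge nR^{-2}$ and $g=\delta+o(1)$ uniformly on $\Sigma$,
\begin{equation}\label{eq:I1}
I_1\le(1+o(1))|\Sigma|+CI_2 .
\end{equation}
The part of $I_2$ outside $B_R$ is at most $r^{-\tau}I_1$. Inside $B_R$, Lemma~\ref{lem:mono}, dyadic summation, and $n\ge2$ give
\[
\int_{\Sigma\cap B_R}|x|^{-2-\tau}\,d\bar\mu\le Cr^{-\tau}R^{-2}|\Sigma\cap B_R| .
\]
Moreover $\sup_{B_R}|x-b|^2\le2\inf_{B_R}|x-b|^2+8R^2$. Therefore $I_2\le Cr^{-\tau}(I_1+|\Sigma|)$, and \eqref{eq:I1} yields
\[
I_1\le(1+o(1))|\Sigma|,\qquad I_2=o(|\Sigma|).
\]
Put $y:=(x-b)/R$ and take $X=x-b$ in \eqref{eq:FV}. By the Cauchy--Schwarz inequality and the last two estimates, the error is $o(|\Sigma|)$. Hence $\int_\Sigma y\cdot\bar\nu\,d\bar\mu=(1+o(1))|\Sigma|$, and so
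\begin{equation}\label{eq:L2}
\int_\Sigma|y-\bar\nu|^2\,d\bar\mu=o(|\Sigma|).
\end{equation}

The field $J(y):=y/\max\{1,|y|\}^{n+1}$ is Lipschitz, fixes unit vectors, and has divergence $(n+1)\mathbf 1_{B_1}$. By \eqref{eq:L2} and the divergence theorem,
\begin{equation}\label{eq:onesheet}
(1+o(1))\frac{|\Sigma|}{R^n}=\frac1{R^n}\int_\Sigma J(y)\cdot\bar\nu\,d\bar\mu=(n+1)\frac{|\Omega\cap B_R(b)|}{R^{n+1}}\le|\Sp^n| .
\end{equation}
By (G1), $|\Sigma\cap B_{R/4}(x)|\ge cR^n$ whenever $x\in\Sigma$ and $|x|\ge R/2$. By \eqref{eq:rR}, such a point exists and $\Sigma$ meets $\overline B_{2R}$. As $\Sigma$ is connected, it follows that $|\Sigma|\ge cR^n$ and $\Sigma\subset B_{CR}$.

Along a subsequence, $b/R\to\xi$ and $R^{-1}\Omega\to E$ in $L^1$. By \eqref{eq:L2}, the perimeter measure of the bounded set $E$ is supported on $\partial B_1(\xi)$, so $E$ is $B_1(\xi)$ or is empty. The lower area bound and \eqref{eq:onesheet} exclude the second case. Then \eqref{eq:onesheet} gives $R^{-n}|\Sigma|\to|\Sp^n|$.
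\end{proof}

\subsection{Estimates at all scales}
In this subsection and the next, $\Sigma_k$ is a round sequence. Thus $|x|\le CR$ on $\Omega$, and $\Theta\le C$. As in \cite{QT}, we look at all scales between $r$ and $R$.

\begin{lemma}\label{lem:scales}
Let $x_k\in\Sigma_k$. A subsequence of $|x_k|^{-1}\Sigma_k$ converges in $C^3_{\rm loc}(\R^{n+1}\setminus\{0\})$, with multiplicity one, to a sphere or a hyperplane. Consequently:
\begin{enumerate}
\item[\textup{(i)}] $|x||\bar A|+|x|^2|\bar\nabla\bar A|\le C$ on $\Sigma$;
\item[\textup{(ii)}] if $\beta\ne0$ and $f$ is a scalar or vector valued function on $\Sigma$ with $|df|\le|x|^{\beta-1}$, then $|f-f_0|\le C_\beta|x|^\beta$ for some constant $f_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|x_k|/R_k$ has a positive limit, then roundness and (G2) give convergence to a sphere. Suppose that $|x_k|/R_k\to0$. Apply \eqref{eq:mono} with $\sigma=\varepsilon R_k$, let $k\to\infty$, and then let $\varepsilon\to0$. A sphere has density at most $1$ at the origin, so
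\[
\limsup_{k\to\infty}\Theta_k(t|x_k|)\le1\qquad\text{for every }t>0 .
\]
A subsequence of $|x_k|^{-1}\Sigma_k$ therefore converges to a varifold with density at most $1$ at infinity. It is stationary in $\R^{n+1}$ by \eqref{eq:FV}. By (G1), its density is at least $1$ on its support away from the origin, and in particular at $y_0:=\lim x_k/|x_k|$. By the monotonicity formula it is a cone of density $1$ with vertex $y_0$. By Allard's theorem it is a hyperplane of multiplicity one, and (G2) applies.

Assertion (i) follows by contradiction. A sphere or a hyperplane remains connected when a point is removed, since $n\ge2$. So, again by contradiction, any $x,x'\in\Sigma$ with $|x|\le|x'|\le2|x|$ are joined in $\Sigma\setminus B_{|x|/C}$ by a curve of length at most $C|x|$. In (ii) this gives $|f(x)-f(x')|\le C|x|^\beta$. Since $\Sigma$ is connected, $|x|$ takes on $\Sigma$ all values between its minimum and its maximum. Let $f_0$ be the value of $f$ at a farthest point if $\beta<0$, and at a nearest point if $\beta>0$. Summing a geometric series proves (ii).
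\end{proof}

\begin{lemma}\label{lem:liouville}
Let $S\subset\R^{n+1}$ be a sphere or a hyperplane, and let $W\in C^1(S\setminus\{0\};\R^{n+1})$. Suppose that $dW$ is everywhere a symmetric trace-free endomorphism of $TS$ and that $|dW|\le|y|^{-1-\tau}$, with $\tau$ as in \eqref{eq:tau}. Then $dW=0$.
\end{lemma}
\begin{proof}
Let $S$ be a hyperplane. Up to a constant, $W$ is a tangent field with zero curl and zero divergence, so the entries of $dW$ are harmonic. If $0\notin S$, they tend to zero at infinity and hence vanish. If $0\in S$, expand them in spherical harmonics. Each coefficient is a combination of integer powers of $|y|$, or of $1$ and $\log|y|$. It is bounded by $C|y|^{-1-\tau}$ for all $|y|>0$, and $\tau\notin\mathbb Z$, so it vanishes.

Let $S$ be a sphere, which we scale to have radius $1$. Put $f:=W\cdot\bar\nu$. Then $\bar\nabla f$ is the tangential part of $W$, and
\[
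\bar\nabla^2f+fI=dW,\qquad\bar\Delta f+nf=0\qquad\text{on }S\setminus\{0\}.
\]
If $0\in S$, then $|f|+|\bar\nabla f|\le2|W|\le C|y|^{-\tau}$. Since $\tau<n-1$, the equation for $f$ holds across the origin in the sense of distributions. In either case $f$ is a spherical harmonic of degree one, so $dW=0$.
\end{proof}

\begin{proposition}\label{prop:umbilic}
On $\Sigma$ we have
\begin{equation}\label{eq:umbilic}
|\bar A-R^{-1}I|+|\mathring A|\le C|x|^{-1-\tau}.
\end{equation}
Moreover, there are $c\in\R^{n+1}$ and $D\in\R$, depending on $k$, such that $|c|\le CR$ and
\begin{equation}\label{eq:cD}
\bar\nu=\frac{x-c}R+O(|x|^{-\tau}),\qquad q:=|x|^2-2c\cdot x=D+O(R|x|^{1-\tau})\qquad\text{on }\Sigma .
\end{equation}
\end{proposition}
\begin{proof}
Let $W:=\bar\nu-x/R$, so that $dW=\bar A-R^{-1}I$. We have $A-\bar A=O(|h||\bar A|+|\partial h|)$ and $\tr A=n/R$. With Lemma~\ref{lem:scales}(i), this comparison and its derivative give
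\begin{equation}\label{eq:trace}
|A-\bar A|+|\tr dW|+|x|\,|\bar\nabla\tr dW|\le C|x|^{-1-\tau}.
\end{equation}
The identities $\bar\Delta\bar\nu=\bar\nabla\tr\bar A-|\bar A|^2\bar\nu$ and $\bar\Delta x=-(\tr\bar A)\bar\nu$ on $\Sigma$ imply
\begin{equation}\label{eq:DeltaW}
\bar\Delta W=\bar\nabla\tr dW-\langle dW,\bar A\rangle\bar\nu .
\end{equation}

Suppose that $\Lambda_k:=\max_{\Sigma_k}|x|^{1+\tau}|dW|$ tends to infinity along a subsequence. Let $x_k$ be a maximum point, put $\rho_k:=|x_k|$, and define on $\rho_k^{-1}\Sigma_k$
\[
W_k(y):=\Lambda_k^{-1}\rho_k^{\tau}\big(W(\rho_ky)-W(x_k)\big).
\]
Then $|dW_k|\le|y|^{-1-\tau}$, with equality at the unit vector $x_k/\rho_k$. By \eqref{eq:trace} and \eqref{eq:DeltaW}, locally away from the origin, $\bar\Delta W_k$ is bounded and $\tr dW_k\to0$. By Lemma~\ref{lem:scales} and interior elliptic estimates, a subsequence of $W_k$ converges in $C^1_{\rm loc}$. The limit satisfies the hypotheses of Lemma~\ref{lem:liouville} and has nonzero differential at one point. This contradiction bounds $\Lambda_k$, and \eqref{eq:umbilic} follows from \eqref{eq:trace}.

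Lemma~\ref{lem:scales}(ii), applied to $W$ with $\beta=-\tau$, gives the first formula in \eqref{eq:cD}, which forces $|c|\le CR$. The gradient of $q$ on $\Sigma$ is the tangential part of $2(x-c)$, so it is $O(R|x|^{-\tau})$. A second application, with $\beta=1-\tau\ne0$, gives the second formula.
\end{proof}

\subsection{The centring identity}

\begin{proposition}\label{prop:centre}
If $m\ne0$ and $\Sigma_k$ is a round sequence, then $\Sigma_k=\cS_{R_k}$ for large $k$.
\end{proposition}
\begin{proof}
Since $\Theta\le C$ and $2\tau>n-1$,
\begin{equation}\label{eq:error}
\int_\Sigma|x|^{-1-2\tau}\,d\bar\mu\le Cr^{n-1-2\tau}=o(1).
\end{equation}
Let $Z:=x-(x\cdot\bar\nu)\bar\nu$. We evaluate $\int_\Sigma\Ric(\nu,Z)\,d\mu$ in two ways.

\medskip\noindent\textit{Step 1: The Codazzi equation.}
We have $\bar\nabla^\Sigma Z=I-(x\cdot\bar\nu)\bar A$. The connections induced on $\Sigma$ by $g$ and $\delta$ differ by $O(|\partial h|+|h||\bar A|)=O(|x|^{-1-\tau})$. Hence, by \eqref{eq:umbilic},
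\[
\nabla^\Sigma Z=\Big(1-\frac{x\cdot\bar\nu}R\Big)I+O(|x|^{-\tau}).
\]
Since $\mathring A$ is trace-free and $H$ is constant, \eqref{eq:codazzi}, \eqref{eq:umbilic}, and \eqref{eq:error} give
\begin{equation}\label{eq:first}
\int_\Sigma\Ric(\nu,Z)\,d\mu=o(1).
\end{equation}

\medskip\noindent\textit{Step 2: A conformal Killing field.}
Let $K:=2(c\cdot x)x-|x|^2c$. From $2x\cdot(x-c)=|x|^2+q$ and $|x|^2(x-c)=K+qx$ we obtain
\[
2\big(x\cdot(x-c)\big)(x-c)=K+q\,(2x-c).
\]
Together with \eqref{eq:cD}, this shows that $Z=Y+O(|x|^{1-\tau})$ on $\Sigma$, where
\[
Y:=x-\frac{K+D(2x-c)}{2R^2}.
\]
The field $Y$ is a conformal Killing field of $\R^{n+1}$, and
\[
\ediv Y=(n+1)\Big(1-\frac D{R^2}-\frac{c\cdot x}{R^2}\Big).
\]
By \eqref{eq:cD}, $|x-c|=(1+o(1))R$ and $q=D+o(R^2)$ on $\Sigma$. Since $q=|x-c|^2-|c|^2$, it follows that $1-D/R^2=|c|^2/R^2+o(1)$.

\medskip\noindent\textit{Step 3: The mass.}
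We have $g(\nu,Z)=0$, $|Z|\le|x|$, and $\cG=O(|x|^{-2-\tau})$. By \eqref{eq:lin}, Step~2, \eqref{eq:error}, and \eqref{eq:poho},
\begin{align*}
\int_\Sigma\Ric(\nu,Z)\,d\mu&=\int_\Sigma\cG(Y,\bar\nu)\,d\bar\mu+o(1)\\
&=-\frac{n-1}2\int_\Omega\fs\,\Big(\frac{|c|^2}{R^2}-\frac{c\cdot x}{R^2}\Big)dx+o(1).
\end{align*}
The domains $\Omega_k$ contain $B_{r_k}$. The functions $c\cdot x/R^2$ are uniformly bounded on them and tend to zero pointwise. By \eqref{eq:s} and dominated convergence,
\[
\int_\Sigma\Ric(\nu,Z)\,d\mu=-\frac{n-1}2\,\fm\,\frac{|c|^2}{R^2}+o(1).
\]

Comparing with \eqref{eq:first} and using $\fm\ne0$, we find $c/R\to0$. Then $|x|/R\to1$ uniformly on $\Sigma$ by \eqref{eq:cD}, and $R^{-1}\Sigma\to\Sp^n$ in $C^3$ by Lemma~\ref{lem:scales}. Proposition~\ref{prop:canonical} completes the proof.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem A]
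Restrict $\F$ to the complement of a closed ball. There $H$ has no zero, so we can choose $N$ with $H>0$. By Proposition~\ref{prop:decay}, $H\le C/|x|$ on $\{|x|\ge\rho_1\}$ for some $\rho_1$.

Let $t$ be a regular value of $H$ with $0<t<\min_{|x|=\rho_1}H$. The set $\{H=t\}\cap\{|x|\ge\rho_1\}$ is a compact hypersurface, hence a finite union of closed leaves. A generic ray from $\partial B_{\rho_1}$ to infinity crosses it an odd number of times, so one of these leaves, say $L_t$, encloses $B_{\rho_1}$. Since $H$ has a positive minimum on each compact annulus, $\min_{L_t}|x|\to\infty$ as $t\to0$.

We claim that $L_t=\cS_{1/t}$ for all small regular values $t$. Otherwise there is a diverging sequence of leaves none of which is canonical. It has a round subsequence by Proposition~\ref{prop:leaves}, contrary to Proposition~\ref{prop:centre}.

Regular values are dense, by Sard's theorem. So the tangent distributions of $\F$ and of the canonical foliation agree on a dense subset of a neighbourhood of infinity. By continuity they agree on the whole neighbourhood.
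\end{proof}

\begin{proof}[Proof of Theorem B]
If no $\rho_*$ has the stated property, there is a diverging sequence of stable CMC hypersurfaces none of which is canonical. It has a round subsequence by Proposition~\ref{prop:stable}, contrary to Proposition~\ref{prop:centre}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:canonical}}\label{app:LS}

We use a Lyapunov--Schmidt reduction, as in \cite{Ye,EK}.

\medskip\noindent\textit{Step 1: Reduction.}
For large $R$ and $|c|\le R/4$, put $\gamma(y):=h(c+Ry)$ on $\{\frac12\le|y|\le2\}$. A dot denotes a first derivative in $c$ or $R$. By \eqref{eq:AF},
\[
\|\gamma\|_{C^3}\le CR^{-\tau},\qquad\|\dot\gamma\|_{C^2}\le CR^{-1-\tau}.
\]
Fix $p>n$. For small $w\in W^{2,p}(\Sp^n)$, let $\cH(w,\gamma)$ be the trace of the shape operator of $\{(1+w(y))y:y\in\Sp^n\}$ in the metric $\delta+\gamma$. The hypersurface $\{c+R(1+w(y))y\}$ has mean curvature $1/R$ for $g$ exactly when $\cH=n$. Write
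\[
\cH(w,\gamma)=n-(\bar\Delta+n)w+\ell(\gamma)+\cQ(w,\gamma),
\]
where $\ell$ is the linearization in $\gamma$ at $(0,0)$. The quantity $\cH$ is a smooth function of $y$, $w$, $\bar\nabla w$, $\bar\nabla^2w$ and of the values of $\gamma$, $\partial\gamma$ at $(1+w)y$, and it is affine in $\bar\nabla^2w$. Hence, when $\varepsilon:=\|w\|_{W^{2,p}}+\|\gamma\|_{C^3}$ is small,
\begin{equation}\label{eq:Q}
\|\cQ\|_{L^p}\le C\varepsilon^2,\qquad\|D\cQ(\dot w,\dot\gamma)\|_{L^p}\le C\varepsilon\big(\|\dot w\|_{W^{2,p}}+\|\dot\gamma\|_{C^2}\big).
\end{equation}

The kernel $\mathcal K$ of $\bar\Delta+n$ is spanned by the coordinate functions, and the operator is an isomorphism from $W^{2,p}\cap\mathcal K^\perp$ onto $L^p\cap\mathcal K^\perp$. By the contraction principle there is $\varepsilon_0>0$ such that, for large $R$, exactly one $w=w_{c,R}\in\mathcal K^\perp$ with $\|w\|_{W^{2,p}}\le\varepsilon_0$ satisfies $\cH(w,\gamma)-n\in\mathcal K$. By the implicit function theorem and elliptic regularity, it is smooth in $(y,c,R)$, and
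\begin{equation}\label{eq:w}
\|w\|_{W^{2,p}}\le CR^{-\tau},\qquad\|\dot w\|_{W^{2,p}}\le CR^{-1-\tau}.
\end{equation}
For this $w$, the equation $\cH=n$ is equivalent to the vanishing of
\[
\Phi(c,R):=2R^n\int_{\Sp^n}(\cH-n)\,y=2R^n\int_{\Sp^n}\big(\ell(\gamma)+\cQ(w,\gamma)\big)\,y .
\]

\medskip\noindent\textit{Step 2: The reduced equation.}
For $a\in\R^{n+1}$, the field $Y_a:=\frac12(1+|y|^2)a-(a\cdot y)y$ is conformal Killing on $\R^{n+1}$, with divergence $-(n+1)\,a\cdot y$. Its restriction to $\Sp^n$ is a tangent conformal Killing field, with divergence $-n\,a\cdot y$. Apply \eqref{eq:codazzi} on $\Sp^n$ with $Z=Y_a$ and the metric $\delta+t\gamma$. The first integral on the right is $O(t^2)$. Differentiating at $t=0$ and returning to the variable $x=c+Ry$, we get
\[
R^{2-n}\int_{\partial B_R(c)}\cG(Y_a,\bar\nu)\,d\bar\mu=-(n-1)\int_{\Sp^n}\ell(\gamma)\,a\cdot y .
\]
By \eqref{eq:poho}, this means that
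\[
2R^n\int_{\Sp^n}\ell(\gamma)\,y=\int_{B_R(c)}\fs(x)\,(c-x)\,dx .
\]
When the right side is differentiated in $c$ or $R$, the boundary term is at most $CR\int_{\partial B_R(c)}|\fs|$, which is $o(1)$ by \eqref{eq:s}. By \eqref{eq:Q} and \eqref{eq:w}, the contribution of $\cQ$ to $\Phi$ is $O(R^{n-2\tau})=o(R)$, and its derivatives are $O(R^{n-1-2\tau})=o(1)$. Using \eqref{eq:s} again, we obtain, uniformly for $|c|\le R/4$ as $R\to\infty$,
\[
\Phi(0,R)=o(R),\qquad\partial_c\Phi=\fm I+o(1),\qquad\partial_R\Phi=o(1).
\]
Thus $c\mapsto c-\Phi(c,R)/\fm$ is a contraction of $\{|c|\le R/4\}$, and $\Phi(\cdot,R)$ has exactly one zero $c(R)$ there. It depends smoothly on $R$, with $c(R)=o(R)$ and $c'(R)=o(1)$.

Let $\cS_R$ be the image of $y\mapsto c(R)+R(1+w_{c(R),R}(y))y$. By \eqref{eq:w}, its unit normal and its velocity with respect to $R$ are both $y+o(1)$. So these spheres move strictly outwards and foliate a neighbourhood of infinity.

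\medskip\noindent\textit{Step 3: Uniqueness.}
Let $\Sigma_k$ be as in the statement. For $\xi$ in a small fixed ball, write $R_k^{-1}\Sigma_k=\{\xi+(1+v_{k,\xi}(y))y\}$. Uniformly in $\xi$ and in $C^2(\Sp^n)$,
\[
1+v_{k,\xi}(y)\longrightarrow-\xi\cdot y+\sqrt{1-|\xi|^2+(\xi\cdot y)^2}.
\]
Hence $\int_{\Sp^n}v_{k,\xi}\,y\to-\frac{|\Sp^n|}{n+1}\xi$ uniformly. By Brouwer's theorem there are $\xi_k\to0$ with $v_{k,\xi_k}\in\mathcal K^\perp$. These functions tend to zero in $C^2$, so Step~1 gives $v_{k,\xi_k}=w_{R_k\xi_k,R_k}$ and $\Phi(R_k\xi_k,R_k)=0$ for large $k$. By Step~2, $R_k\xi_k=c(R_k)$, that is, $\Sigma_k=\cS_{R_k}$. \qed

\end{document}
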